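\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\pa}{\partial}
\newcommand{\CIc}{\mathcal C^\infty_c}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}

\begin{document}

\title[Dahlberg's theorem for sums of squares]{Dahlberg's theorem for
sums of squares of vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the harmonic measure of an arbitrary H\"ormander operator
$\sum X_j^*X_j$ on an arbitrary bounded Lipschitz domain has the same
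null sets as the horizontal perimeter, and that the Poisson kernel is
square integrable. Nothing is assumed about the characteristic points.
The main tool is a family of regularizing operators composed with flows
that enter the domain. We deduce that the $L^2$ Dirichlet problem is
solvable on every $C^{1,1}$ domain in a Carnot group of step two, without
the outer ball condition of Capogna, Garofalo, and Nhieu. Finally, we show
that harmonic measure is an $A_\infty$ weight on intrinsic Lipschitz
domains in the Heisenberg groups $\HH^k$, $k\ge2$.
\end{abstract}

\maketitle \tableofcontents

\section*{Introduction}

Let $X_1,\ldots,X_m$ be smooth vector fields on $\RR^n$ that satisfy
H\"ormander's bracket condition, let $L=\sum X_j^*X_j$, and let $\Omega$
be a bounded domain. The Dirichlet problem for $L$ in $\Omega$ is solved
by integrating the boundary data against the harmonic measure $\omega^x$.
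A basic question is whether this measure is given by a Poisson kernel. For
the Laplacian, Dahlberg's theorem \cite{Dahlberg} gives a positive, square
integrable kernel on every Lipschitz domain. For $L$ the question has, to
our knowledge, remained open even for smooth domains. The difficulty comes
from the {\em characteristic set}, where all the $X_j$ are tangent to
$\pa\Omega$.

Away from that set, solutions are regular up to a sufficiently smooth
boundary \cite{BGM, Derridj1, KN}. Jerison \cite{Jerison81} showed that
this fails at characteristic points, already for a paraboloid in the
Heisenberg group. Later work excluded his example by geometric
hypotheses, see for instance \cite{CGN98, CGN02, LU, Vassilev}. The most
general result we know is that of Capogna, Garofalo, and Nhieu
\cite{CGN08}. They prove mutual absolute continuity and reverse H\"older
inequalities on smooth domains that are non-tangentially accessible (NTA)
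and satisfy a uniform outer ball condition. Neither of these two conditions
follows from smoothness \cite{Jerison81, MM}. For rough boundaries,
Orponen and Villa \cite{OV} solved the $L^2$ Dirichlet problem on the
Lipschitz graph domains in $\HH^1$ that are invariant under the center.

In the present paper we answer the question for all $L$ and all bounded
Lipschitz domains. Let $\sigma$ be the surface measure, $\nu$ the unit
normal, and $w=(\sum\langle X_j,\nu\rangle^2)^{1/2}$. The measure
$\sigma_X=w\sigma$ is the horizontal perimeter. Theorem \ref{thm.main}
states that
\begin{equation*}
  \omega^x=P^x\sigma_X,\qquad P^x>0\quad \sigma_X\text{-a.e.},\qquad
  \int_{\{w>0\}}(P^x)^2\,d\sigma<\infty .
\end{equation*}
In particular, the characteristic set never carries harmonic measure,
although it may have positive area. On $C^{1,1}$ domains in groups of step
two, which include Jerison's example, the estimate is scale invariant and
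solves the Dirichlet problem in $L^p(\sigma_X)$ for $p\ge2$ (Theorem
\ref{thm.step2}).

The classical proof by a Rellich identity \cite{JK} differentiates the
equation along a vector field $e$ transverse to the boundary. For $L$ this
produces the commutators $[X_j,e]$, which the energy does not control. We
use instead one-sided mollifiers. These resemble operators of Ammann,
Lauter, and Nistor \cite{ALN}, who build
their calculus by adjoining to the usual quantization the products of
regularizing operators with flows of vector fields. The semi-classical
form of such a product is
\begin{equation}\label{eq.intro}
  S_h=b(hD)\,\psi_{-he},\qquad b\in S^{-\infty},
\end{equation}
where $\psi_V$ denotes composition with the time one flow of $V$. In
\cite{ALN} the flows are tangent to the boundary. Ours push supports into
the domain, so that $S_h$ preserves the Dirichlet condition. The
commutators $[X_j,S_h]$ remain in the calculus and are no larger than
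$1-S_h$. Subellipticity then starts a bootstrap that ends exactly at half
a derivative, which is what a Poisson kernel requires. Testing an equation with inward translates
of the solution is due, for elliptic equations, to Savar\'e \cite{Savare}.

A Lipschitz domain is one that is locally preserved by the flows of an
open cone of vector fields. If the cone is taken with respect to the
dilations of the Heisenberg group, one obtains the intrinsic Lipschitz
domains of Franchi, Serapioni, and Serra Cassano \cite{FSSC}, whose
boundaries may be Euclidean fractals. We prove the $A_\infty$ form of
Dahlberg's theorem for these domains in $\HH^k$, $k\ge2$ (Corollary
\ref{cor.intr}). This needs a different argument, which rests on the strong
geometric lemma of Chousionis, Li, and Young \cite{CLY}. We do not decide
the case of intrinsic Lipschitz domains in $\HH^1$.

The plan of the paper is the following. Section \ref{sec.prel} recalls
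what we need about H\"ormander vector fields and harmonic measure. In
Section \ref{sec.flows} we introduce the operators $S_h$ and estimate the
energy of a solution in a boundary layer. Section \ref{sec.main} proves
the main theorem. In Section \ref{sec.prop} we derive reverse H\"older
inequalities in groups of step two, and Section \ref{sec.intr} treats
intrinsic Lipschitz domains.

\section{H\"ormander vector fields and harmonic measure}\label{sec.prel}

We begin by fixing the notation and stating the known results that will
be used.

\subsection{Preliminaries}
Functions and vector fields are real, $n\ge2$, and a {\em domain} is a
connected open set. The fields $X_j$ satisfy the bracket condition on all
of $\RR^n$. (Fields given only near $\overline\Omega$ can be cut off and
completed to such a system.) We write $Xu=(X_1u,\ldots,X_mu)$. We denote by
$d$ the Carnot--Carath\'eodory distance, by $B(p,r)$ its balls, and by
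$B_a$ the Euclidean ball of radius $a$ about the origin. The norm of
$H^s(\RR^n)$ is $\|\cdot\|_s$, and $|A|$ is the Lebesgue measure of $A$.
The symbols $\lesssim$ and $\approx$ denote inequalities up to constants.

\begin{definition}
A {\em system} on $B_a$ consists of smooth vector fields
$Y_1,\ldots,Y_m$ and a smooth function $\varpi>0$. A family of systems is
{\em uniform} if each derivative of $\varpi$, of $1/\varpi$, and of the
coefficients of the $Y_j$ is bounded uniformly, and if there are $N$ and
$c>0$ such that, at each point, some $n$ brackets of length at most $N$
have determinant at least $c$ in absolute value.
\end{definition}

\begin{theorem}\label{thm.known}
The following hold.
\begin{enumerate}[(a)]
\item {\rm(\cite{Hormander, Kohn}, see also \cite{Street}.)} For a uniform
family there is $\kappa\in(0,1]$ such that
$\|F\|_{s+\kappa}\le C_s(\|YF\|_s+\|F\|_s)$ for all $F$ supported in
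$B_{3a/4}$, with $C_s$ independent of the system.
\item {\rm(\cite{NSW}, see also \cite{Street}.)} For $p$ in a compact set
and $r$ small, $|B(p,2r)|\lesssim|B(p,r)|$. There are diffeomorphisms
$\Phi_{p,r}$ of $B_1$ onto open subsets of $B(p,r)$, with
$\Phi_{p,r}(0)=p$, such that the systems
\[
 Y_j=\Phi_{p,r}^*(rX_j),\qquad \varpi=|\det D\Phi_{p,r}|/|B(p,r)|
\]
form a uniform family.
\item {\rm(\cite{CDG}.)} For $p$ in a compact set and $r$ small, a
solution $u\ge0$ of $Lu=0$ in $B(p,Cr)$ satisfies
$\sup_{B(p,r)}u\le C\inf_{B(p,r)}u$.
\item {\rm(\cite{Bony, Hormander}.)} Let the $Y_j$ satisfy the bracket
condition on a domain, and let $u\ge0$ be such that
$\sum Y_j^*(\varpi Y_ju)$ is smooth and non-negative. Then $u$ is smooth,
and it is either positive or identically zero.
\end{enumerate}
\end{theorem}

\subsection{Harmonic measure}
Let $W^1=\{u\in L^2(\RR^n):Xu\in L^2\}$. For a bounded open set $\Omega$,
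let $H_0(\Omega)$ be the closure of $\CIc(\Omega)$ in $W^1$. If
$u\in H_0(\Omega)$, then $u$ and $Xu$ vanish almost everywhere outside
$\Omega$. Also $\|u\|_0\lesssim\|Xu\|_0$, by Theorem \ref{thm.known}(a) and
compactness. Lipschitz functions that vanish outside $\Omega$ belong to
$H_0(\Omega)$.

Let $\Omega$ be a bounded domain. For $f\in W^1$ there is a unique
$u_f\in f+H_0(\Omega)$ with $Lu_f=0$ in $\Omega$. It is smooth in $\Omega$,
and $u_f(x)$ depends continuously on $f\in W^1$. If $f$ is Lipschitz, the
weak maximum principle places the values of $u_f$ in $\Omega$ between the
extreme values of $f$ on $\pa\Omega$. Hence $u_f(x)=\int f\,d\omega^x$ for a
probability measure $\omega^x$ on $\pa\Omega$, the {\em harmonic measure}.
Exhausting $\Omega$ by regular open sets shows that $u_f$ is the usual
Perron--Wiener solution. By Harnack's inequality, the measures $\omega^x$
are uniformly comparable for $x$ in a compact subset of $\Omega$.

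It is convenient to average over the pole. Fix $g\in\CIc(\Omega)$ with
$g\ge0$ and $\int g=1$, and put $\omega=\int g(x)\,\omega^x dx$. Let
$G\in H_0(\Omega)$ solve $LG=g$, so that $G>0$ in $\Omega$. We have
$0=\int XG\cdot Xu_f=\int XG\cdot Xf+\int g(u_f-f)$. Therefore
\begin{equation}\label{eq.riesz}
  \int f\,d\omega=-\int XG\cdot Xf,\qquad
  f\in\CIc(\RR^n\smallsetminus\supp g).
\end{equation}

\begin{lemma}\label{lem.mono}
Let $\tilde\Omega\subset\Omega$ be bounded domains and
$x\in\tilde\Omega$. Then $\tilde\omega^x(E)\le\omega^x(E)$ for every compact
set $E\subset\pa\Omega\cap\pa\tilde\Omega$.
\end{lemma}

\begin{proof}
Let $f\in\CIc(\RR^n)$, $f\ge 1_E$, and choose $v_l\in\CIc(\Omega)$ tending
to $u_f-f$ in $W^1$. The Lipschitz functions $f_l=(f+v_l)_+$ satisfy
$f_l\ge1_E$ and tend to $u_f$ in $W^1$. Since $u_f$ is a solution in
$\tilde\Omega$, we get
$\tilde\omega^x(E)\le\int f_l\,d\tilde\omega^x\to u_f(x)=\int f\,d\omega^x$.
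Now let $f$ decrease to $1_E$.
\end{proof}

\subsection{Lipschitz domains}
A bounded domain is {\em Lipschitz} if, near each boundary point and after
a rotation, it has the form $\{\rho>0\}$, where $\rho=x_n-\varphi(x')$ and
$\varphi$ is Lipschitz. We define $\sigma$, $w$, and $\sigma_X=w\sigma$ as
in the Introduction. The characteristic set is $\{w=0\}$. Since
$\nabla\rho$ does not depend on $x_n$, every continuous $f$ supported in
such a chart satisfies
\begin{equation}\label{eq.layer}
  \lim_{h\to0}\frac1h\int_{\{0<\rho<h\}}f^2|X\rho|^2\,dx
  =\int f^2w^2|\nabla\rho|\,d\sigma .
\end{equation}

The Heisenberg group $\HH^k$ is $\RR^{2k}_z\times\RR_t$, with the left
invariant fields $X_j=\pa_{z_j}-\frac12z_{k+j}\pa_t$ and
$X_{k+j}=\pa_{z_{k+j}}+\frac12z_j\pa_t$, $1\le j\le k$.

\begin{examples}\label{ex}
\begin{enumerate}[(a)]
\item If $\pa\Omega$ is smooth, then $\sigma(\{w=0\})=0$ \cite{Derridj2}.
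\item In $\HH^1$ there are $C^{1,\alpha}$ domains, for each $\alpha<1$,
with $\sigma(\{w=0\})>0$ \cite{Balogh}.
\item Let $\Omega\subset\HH^k$ be a smooth domain that agrees near the
origin with $\{t>-M|z|^2\}$. For large $M$, the function $|XG|$ is
unbounded near the origin \cite{Jerison81}, and the outer ball condition
fails there.
\end{enumerate}
\end{examples}

\section{Flows and regularizing operators}\label{sec.flows}

{\em In this section $(Y,\varpi)$ belongs to a uniform family of systems on
$B_a$, and $\Omega=\{\rho>0\}\subset B_a$, where $\rho$ is Lipschitz and
\begin{equation}\label{eq.cone}
  |\nabla\rho|\le K,\qquad e\cdot\nabla\rho\ge K^{-1}\quad\text{a.e.}
\end{equation}
for a unit vector $e$ and some $K\ge1$. Constants depend only on the
family, on $a$, and on $K$.} The space $H_0(\Omega)$ is defined using the
fields $Y_j$. When we use the Fourier transform, we multiply the $Y_j$ by a
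fixed function in $\CIc(B_a)$ that equals $1$ on $B_{9a/10}$.

\subsection{The operators $S_h$}
Fix a smooth function $\phi\ge0$ of integral one, supported in
$\{|\xi|<1/(2K^2)\}$, and let $b=\hat\phi$. We regard $e$ as a constant
vector field. The operator \eqref{eq.intro} is then
\[
  S_hF(x)=\int\phi(\xi)\,F\big(x-h(e+\xi)\big)\,d\xi,\qquad
  0<h\le h_0:=\min(1,a/20).
\]

\begin{lemma}\label{lem.S}
The operators $S_h$ have the following properties.
\begin{enumerate}[(i)]
\item If $F\in L^2$ vanishes outside $\Omega\cap B_{3a/4}$, then
$S_hF\in\CIc(\Omega\cap B_{9a/10})$, and $S_hF=0$ where $\rho<h/(2K)$.
\item For all $F\in L^2$,
\[
  \|(1-S_h)F\|_0^2\lesssim\int\min(1,h^2|\eta|^2)\,|\hat F(\eta)|^2d\eta
  \lesssim\langle(1-S_h)F,F\rangle .
\]
\item For $0\le\theta\le1$ and $s\in\RR$,
\[
  \|(1-S_h)F\|_{s-\theta}+\|[Y_j,S_h]F\|_{s-\theta}
  \le C_{s,\theta}\,h^\theta\|F\|_s .
\]
\end{enumerate}
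\end{lemma}

\begin{proof}
By \eqref{eq.cone}, $\rho(x+h(e+\xi))\ge\rho(x)+h/(2K)$ for
$x\in B_{3a/4}$ and $\xi\in\supp\phi$. This gives (i).

The symbol of $1-S_h$ is $q(h\eta)$, where
$q(\eta)=1-\exp(-ie\cdot\eta)\,b(\eta)$. We have
$|q(\eta)|\lesssim\min(1,|\eta|)$. The function
\[
 \operatorname{Re}q(\eta)=\int\phi(\xi)\big(1-\cos((e+\xi)\cdot\eta)\big)d\xi
\]
is positive for $\eta\ne0$, has a positive definite Hessian at $0$, and
tends to $1$ at infinity. It is therefore bounded below by
$c\min(1,|\eta|^2)$, and (ii) follows.

Since $1-q$ is a Schwartz function and $q(0)=0$, we have
$|\pa_\eta^\alpha[q(h\eta)]|\le C_\alpha h^\theta(1+|\eta|)^{\theta-|\alpha|}$.
Thus $h^{-\theta}(1-S_h)$ is a bounded family of pseudodifferential
operators of order $\theta$ and type $(1,0)$. So is its commutator with
$Y_j$. This proves (iii).
\end{proof}

\subsection{The energy in a boundary layer}
By a {\em local solution} we mean a function $v$ such that $v$ and $Yv$ are
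in $L^2(B_a)$, $\zeta v\in H_0(\Omega)$ for all $\zeta\in\CIc(B_a)$, and
\begin{equation}\label{eq.weak}
  \int Yv\cdot Yf\;\varpi\,dx=0,\qquad f\in H_0(\Omega).
\end{equation}
We write $\|v\|$ for the norm in $L^2(B_a)$.

\begin{proposition}\label{prop.half}
Let $v$ be a local solution, $\zeta\in\CIc(B_{3a/4})$, and $F=\zeta v$.
Then, for $h\le h_0$,
\begin{equation}\label{eq.besov}
  \int\min(1,h^2|\eta|^2)\,|\widehat{YF}(\eta)|^2d\eta\le C_\zeta\,h\|v\|^2 .
\end{equation}
Consequently, for $h\le h_0/(2K)$,
\begin{equation}\label{eq.energy}
  \int_{B_{a/2}\cap\{\rho<h\}}|Yv|^2\,dx\le Ch\|v\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Assume $\|v\|=1$. Equation \eqref{eq.weak} says that
$\sum Y_j^*Y_jv=\varpi^{-1}Y\varpi\cdot Yv$ in $\Omega$. Hence
\[
  \langle YF,Yf\rangle=\langle\gamma,f\rangle,\quad f\in H_0(\Omega),
  \qquad \gamma=c_0v+\sum c_jY_jv,
\]
where the $c_j$ are smooth, with uniform bounds, and supported in
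$\supp\zeta$. By Lemma \ref{lem.S}(i) we may take $f=F-S_hF$. This gives
\begin{equation}\label{eq.basic}
  \sum_j\langle(1-S_h)Y_jF,Y_jF\rangle
  =\langle\gamma,(1-S_h)F\rangle+\sum_j\langle Y_jF,[Y_j,S_h]F\rangle .
\end{equation}

Call $s\ge0$ {\em admissible} if
$\|\zeta v\|_s+\|Y(\zeta v)\|_s\le C_\zeta$ for every
$\zeta\in\CIc(B_{3a/4})$. Taking $f=\zeta^2v$ in \eqref{eq.weak} shows that
$0$ is admissible. Suppose that $s$ is admissible. Then $\gamma$ and $YF$
are bounded in $H^s$, and $F$ is bounded in $H^{s+\kappa}$ by Theorem
\ref{thm.known}(a). Put $\theta=\min(1,2s+\kappa)$, so that
$s+\kappa-\theta\ge-s$. By Lemma \ref{lem.S}(iii), the functions
$(1-S_h)F$ and $[Y_j,S_h]F$ are $O(h^\theta)$ in $H^{-s}$. Equation
\eqref{eq.basic} and Lemma \ref{lem.S}(ii) now give
\[
  \int\min(1,h^2|\eta|^2)\,|\widehat{YF}|^2d\eta\le C_\zeta h^\theta .
\]
If $\theta=1$, this is \eqref{eq.besov}. If $\theta<1$, summation over
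dyadic values of $h$ bounds $YF$ in $H^{s'}$ for every
$s'<\theta/2=s+\kappa/2$. Thus $s+\kappa/4$ is admissible, and we reach
$\theta=1$ after finitely many steps.

For \eqref{eq.energy}, take $\zeta=1$ on $B_{a/2}$. By Lemma
\ref{lem.S}(i), $Y_jF=(1-S_h)Y_jF$ where $\rho<h/(2K)$. By Lemma
\ref{lem.S}(ii) and \eqref{eq.besov}, the square of the $L^2$ norm of the
right hand side is $O(h)$.
\end{proof}

The following consequence takes the place of the Rellich identity.

\begin{corollary}\label{cor.flux}
For every local solution $v$ and every $f\in\CIc(B_{a/2})$,
\[
  \Big|\int Yv\cdot Yf\;\varpi\,dx\Big|^2\le C\|v\|^2\,
  \liminf_{h\to0}\frac1h\int_{\{0<\rho<h\}}f^2|Y\rho|^2\,dx .
\]
\end{corollary}

\begin{proof}
Let $\chi_h=1-\min(1,\rho_+/h)$. Then $f(1-\chi_h)\in H_0(\Omega)$, and
$Yv=0$ outside $\Omega$. By \eqref{eq.weak},
\[
  \int Yv\cdot Yf\;\varpi\,dx=\int_{\{0<\rho<h\}}
  \big(\chi_hYv\cdot Yf-h^{-1}f\,Yv\cdot Y\rho\big)\varpi\,dx .
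\]
The first term tends to zero with $h$. To the second we apply the
Cauchy--Schwarz inequality and \eqref{eq.energy}.
\end{proof}

\section{The Poisson kernel}\label{sec.main}

We return to the fields $X_j$ on $\RR^n$ and prove our main result.

\begin{theorem}\label{thm.main}
Let $X_1,\ldots,X_m$ satisfy H\"ormander's condition, and let $\Omega$ be a
bounded Lipschitz domain. Then $\omega^x$ and $\sigma_X$ are mutually
absolutely continuous for every $x\in\Omega$. The density
$P^x=d\omega^x/d\sigma_X$ satisfies $\int_{\{w>0\}}(P^x)^2d\sigma\le C$,
uniformly for $x$ in a compact subset of $\Omega$.
\end{theorem}

\begin{proof}
We first outline the argument. The existence and the square integrability
of $P^x$ follow directly from Corollary \ref{cor.flux}. To prove that
$P^x>0$, we pass to a subdomain whose boundary is transverse to one of the
$X_j$. There the corollary applies at every scale. If $P^x$ vanished on a
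set of positive perimeter, blowing up $G$ at a point of density would
contradict the strong maximum principle. Throughout, it is enough to
consider the averaged measure $\omega$.

\smallskip
{\em Step 1: the kernel exists.} Cover $\pa\Omega$ by finitely many small
Euclidean balls whose doubles lie in graph charts and miss $\supp g$. In
each of the doubles, $G$ is a local solution with $\varpi=1$. Equations
\eqref{eq.riesz} and \eqref{eq.layer}, Corollary \ref{cor.flux}, and a
partition of unity give
\[
  \Big|\int f\,d\omega\Big|\le C\|wf\|_{L^2(\sigma)},\qquad f\in\CIc(\RR^n).
\]
So $wf\mapsto\int f\,d\omega$ extends to a bounded functional on
$L^2(\sigma)$. Hence $\omega=Pw\sigma$ with $P\in L^2(\sigma)$.

\smallskip
{\em Step 2: a non-characteristic subdomain.} It remains to show that
$\omega(E)>0$ whenever $E\subset\{w>0\}$ is compact and $\sigma(E)>0$. We
are free to shrink $E$. So we assume that $E$ is the graph of $\varphi$
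over a compact set $E_0$ in one chart. By the theorems of Rademacher,
Egorov, and Lusin, we may also assume that $\varphi$ is differentiable at
the points of $E_0$, uniformly, and that $\nabla\varphi$ is continuous on
$E_0$.

Let $p_0=(z_0,\varphi(z_0))$ lie in the support of $\sigma|_E$, and put
$\lambda=\nabla\varphi(z_0)$. After renumbering the fields and changing a
sign, $X_1(x_n-\lambda\cdot x')>0$ at $p_0$. Given $\varepsilon>0$, choose a
small ball $U$ about $z_0$, and replace $E_0$ by its intersection with a
smaller closed concentric ball, so that
\[
  \varphi(x')\le\varphi(z)+\lambda\cdot(x'-z)+\varepsilon|x'-z|,
  \qquad z\in E_0,\ x'\in U .
\]
Let $\tilde\varphi(x')$ be the minimum of the right hand side over
$z\in E_0$. Then $\tilde\varphi\ge\varphi$ on $U$, with equality on $E_0$,
and $|\nabla\tilde\varphi-\lambda|\le\varepsilon$. Put
$\rho=x_n-\tilde\varphi(x')$ and
$\tilde\Omega=\{x'\in U,\ 0<\rho<\tau\}$. If $\varepsilon$, $U$, and $\tau$
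are small, then $\tilde\Omega\subset\Omega$ and
\begin{equation}\label{eq.trans}
  X_1\rho\ge c>0\quad\text{a.e. near the closure of }\tilde\Omega .
\end{equation}
By Lemma \ref{lem.mono}, we may replace $\Omega$ by $\tilde\Omega$. From now
on $\omega$ and $G$ refer to this domain, and we assume that
$\omega(E)=0$.

\smallskip
{\em Step 3: a point of density.} Let $\Gamma=\{\rho=0\}$ and
$\Gamma(p,r)=\Gamma\cap B(p,r)$. By \eqref{eq.trans}, the time at which an
integral curve of $X_1$ meets $\Gamma$ is a Lipschitz function of its
initial point, of size comparable to $|\rho|$. Thus
$(q,t)\mapsto\exp(tX_1)q$ is bi-Lipschitz from a neighborhood of
$E\times\{0\}$ in $\Gamma\times\RR$ onto an open set. This map sends
$\Gamma(p,r)\times(-r,r)$ into $B(p,2r)$. Since $|\rho|\lesssim r$ on
$B(p,r)$, the image of $\Gamma(p,Cr)\times(-Cr,Cr)$ contains $B(p,r)$. By
volume doubling,
\begin{equation}\label{eq.sigma}
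  \sigma(\Gamma(p,r))\approx|B(p,r)|/r
\end{equation}
for $p\in\Gamma$ near $E$ and small $r$. So $\sigma$ is locally doubling for
the metric $d$. By the Lebesgue density theorem \cite{Heinonen}, there is
$p\in E$ with
\begin{equation}\label{eq.density}
  \sigma(\Gamma(p,r)\smallsetminus E)/\sigma(\Gamma(p,r))\to0,\qquad r\to0 .
\end{equation}

The point $p_t=\exp(tX_1)p$ satisfies $\rho(p_t)\ge ct$, so
$B(p_t,c't)\subset\Omega$ for small $t>0$. Harnack's inequality along this
curve gives $G(p_{t/2})\gtrsim G(p_t)$, and $G\approx G(p_t)$ on
$B(p_t,c''t)$. Hence there is $N$ such that, for small $r$,
\begin{equation}\label{eq.lower}
  M(r):=\int_{B(p,r)}G^2\,dx\gtrsim r^N .
\end{equation}

\smallskip
{\em Step 4: the blow-up.} Let $\Phi_r=\Phi_{p,r}$ and $(Y,\varpi)$ be as in
Theorem \ref{thm.known}(b), and put $\rho_r=r^{-1}\rho\circ\Phi_r$. For a
bracket $Y_I$ of length $|I|$ we have
$Y_I\rho_r=r^{|I|-1}(X_I\rho)\circ\Phi_r$. Therefore $|\nabla\rho_r|\le C$
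and $Y_1\rho_r\ge c$. It follows that $\rho_r$ satisfies \eqref{eq.cone} on a
ball $B_a$, with $e=Y_1(0)/|Y_1(0)|$ and with $a$ and $K$ independent of
$r$. As the $Y_j$ are uniformly bounded, there is $\vartheta\in(0,1)$ with
$B(p,\vartheta r)\subset\Phi_r(B_{a/4})$.

By \eqref{eq.lower}, the inequality $M(\vartheta r)\ge\vartheta^{N+1}M(r)$
holds along some sequence $r\to0$. Along this sequence, the functions
\[
  v_r=\big(|B(p,r)|/M(r)\big)^{1/2}\,G\circ\Phi_r
\]
are non-negative local solutions, with $\|v_r\|_{L^2(B_a)}\lesssim1$ and
$\|v_r\|_{L^2(B_{a/4})}\gtrsim1$. By \eqref{eq.riesz}, the functional
$\mu_r(f)=-\int Yv_r\cdot Yf\,\varpi\,dx$ is a positive multiple of the
pull-back of $\omega$. Corollary \ref{cor.flux}, a change of variables,
\eqref{eq.layer}, and \eqref{eq.sigma} give
\[
  |\mu_r(f)|^2\lesssim\frac1{\sigma(\Gamma(p,r))}
  \int_\Gamma(f\circ\Phi_r^{-1})^2d\sigma,\qquad f\in\CIc(B_{a/2}).
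\]
Thus, on $B_{a/2}$, the measure $\mu_r$ has a density that is bounded in
$L^2$ of the normalized surface measure. This density vanishes on
$\Phi_r^{-1}(E)$. By \eqref{eq.density} and the Cauchy--Schwarz inequality,
$\mu_r(B_{a/2})\to0$.

We pass to a subsequence along which $(Y,\varpi)$ converges in
$\mathcal C^\infty(B_a)$. The limit satisfies the bracket condition. The
functions $v_r$ are locally bounded in $H^\kappa$ on $B_{3a/4}$, as we saw
in the proof of Proposition \ref{prop.half}. So we may assume that
$v_r\to v$ in $L^2(B_{a/2})$. Then $v\ge0$, $v\ne0$, and
$\sum Y_j^*(\varpi Y_jv)=0$ in all of $B_{a/2}$ for the limit system. By
Theorem \ref{thm.known}(d), $v$ has a positive lower bound on $B_{a/4}$. On
the other hand, $\rho_r(0)=0$ and \eqref{eq.cone} show that each $v_r$
vanishes on a cone of fixed aperture with vertex $0$. This contradicts the
convergence in $L^2$ and completes the proof.
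\end{proof}

Together with Example \ref{ex}(a), the theorem has the following
consequence.

\begin{corollary}
The characteristic set of a bounded Lipschitz domain has harmonic measure
zero. On every smooth bounded domain, harmonic measure and surface measure
are mutually absolutely continuous.
\end{corollary}

Two remarks show that the statement of the theorem is sharp.

\begin{remark}
One cannot replace $\sigma_X$ by $\sigma$ in the first assertion of Theorem
\ref{thm.main}. In Example \ref{ex}(b), the characteristic set has positive
area and no harmonic measure.
\end{remark}

\begin{remark}
The exponent $2$ cannot be raised, already for the Laplacian. Near a plane
corner of angle $\alpha$ the Poisson kernel behaves like
$|x|^{\pi/\alpha-1}$, and $\alpha$ may be arbitrarily close to $2\pi$.
\end{remark}

\section{Properties of the Poisson kernel in groups of step two}
\label{sec.prop}

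{\em From now on $\RR^n$ is a Carnot group of step two in exponential
coordinates, the $X_j$ form a left invariant basis of the first layer, and
$Q$ is the homogeneous dimension.} Thus $-L=\Delta:=\sum X_j^2$. We write
$\delta(x)=d(x,\pa\Omega)$ and $\Gamma(p,r)=\pa\Omega\cap B(p,r)$ for
$p\in\pa\Omega$. All radii are smaller than a constant that depends on
$\Omega$.

\subsection{Non-tangentially accessible domains}
A bounded domain $\Omega$ is {\em NTA} if two conditions hold. First, each
ball $B(p,r)$, $p\in\pa\Omega$, contains a ball $B(A_r(p),cr)\subset\Omega$
and a ball of radius $cr$ disjoint from $\Omega$. Second, any two points
$x,y\in\Omega$ with $d(x,y)\le N\min(\delta(x),\delta(y))$ are joined by a
Harnack chain of at most $C(N)$ balls. On such a domain all boundary points
are regular, and Capogna and Garofalo \cite{CG98} proved the following,
for some constants $C$ and $\alpha>0$.
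\begin{enumerate}
\item[(N1)] If $u\ge0$ is harmonic in $\Omega\cap B(p,Cr)$ and vanishes
continuously on $\Gamma(p,Cr)$, then
$u\le C(\delta/r)^\alpha u(A_r(p))$ in $\Omega\cap B(p,r)$.
\item[(N2)] $\omega(\Gamma(p,r))\approx r^{Q-2}G(A_r(p))$, and $\omega$ is
doubling.
\item[(N3)] For $f\in L^1(\omega)$, the function $u(x)=\int f\,d\omega^x$
tends to $f$ non-tangentially $\omega$-a.e. Its non-tangential maximal
function $u^*$ is at most $CM_\omega f$, where $M_\omega$ is the
Hardy--Littlewood maximal operator of $\omega$.
\end{enumerate}

The boundary is {\em Ahlfors regular} if the horizontal perimeter
satisfies $\sigma_X(\Gamma(p,r))\approx r^{Q-1}$. We say that
$\omega\in RH_q$ if $\omega=P\sigma_X$ and, for all $\Gamma=\Gamma(p,r)$,
\[
  \Big(\frac1{\sigma_X(\Gamma)}\int_\Gamma P^q\,d\sigma_X\Big)^{1/q}
  \lesssim\frac{\omega(\Gamma)}{\sigma_X(\Gamma)} .
\]
The class $A_\infty$ is the union of the classes $RH_q$, $q>1$. A doubling
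measure in $A_\infty$ has the same null sets as $\sigma_X$.

Let $\Omega$ be NTA with Ahlfors regular boundary, and let
$\omega\in RH_q$. Gehring's lemma improves $q$ slightly. H\"older's
inequality and the maximal theorem for $\sigma_X$ then show that $M_\omega$
is bounded on $L^p(\sigma_X)$ for $p\ge q/(q-1)$. By (N3), for such $p$
{\em the Dirichlet problem is solvable in $L^p$}. This means that, for
$f\in L^p(\sigma_X)$, the function $u$ has non-tangential limit $f$ almost
everywhere and $\|u^*\|_{L^p(\sigma_X)}\lesssim\|f\|_{L^p(\sigma_X)}$.

\subsection{The reverse H\"older inequality}
In step two, the class of $C^{1,1}$ domains is stable under blow-up, also
at characteristic points. This makes Corollary \ref{cor.flux} scale
invariant.

\begin{theorem}\label{thm.step2}
Let $\Omega$ be a bounded $C^{1,1}$ domain in a Carnot group of step two.
Then $\omega\in RH_2$, and the Dirichlet problem is solvable in $L^p$ for
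all $p\ge2$.
\end{theorem}

\begin{proof}
The domain is NTA \cite{MM} and its boundary is Ahlfors regular
\cite{CG06}. Let $\rho$ be a $C^{1,1}$ defining function, positive in
$\Omega$. For $p\in\pa\Omega$, let $\Phi$ be the dilation by $r$ followed by
the left translation by $p$. Since the step is two, $\Phi$ is affine, with
linear part of norm $O(r)$. So $\nabla(\rho\circ\Phi)$ has Lipschitz
constant $O(r^2)$. Its value at $0$ is $(rX\rho(p),r^2T\rho(p))$, where $T$
is a basis of the second layer, and this vector has length
$\Lambda\gtrsim r^2$. Hence $\hat\rho=\Lambda^{-1}\rho\circ\Phi$ satisfies
\eqref{eq.cone} with $K=2$ on a ball $B_a$ independent of $p$ and $r$.

We apply Corollary \ref{cor.flux} to $G\circ\Phi$, with $Y=X$ and
$\varpi=1$. We have $|X\hat\rho|^2\lesssim|X\hat\rho|$. By the coarea
formula, the limit in that corollary is therefore bounded by a constant
times the integral of $f^2$ against the perimeter of $\Phi^{-1}(\Omega)$.
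The Dirichlet integral and the perimeter are left invariant and
homogeneous, of degrees $Q-2$ and $Q-1$. Thus, for $f\in\CIc(B(p,cr))$,
\[
  \Big|\int fP\,d\sigma_X\Big|\lesssim
  r^{Q-2}\Big(\sup_{B(p,Cr)}G\Big)\,r^{(1-Q)/2}\|f\|_{L^2(\sigma_X)} .
\]
By (N1) and (N2), $r^{Q-2}\sup_{B(p,Cr)}G\lesssim\omega(\Gamma(p,cr))$. By
duality,
\[
 \int_{\Gamma(p,cr)}P^2d\sigma_X\lesssim r^{1-Q}\omega(\Gamma(p,cr))^2 ,
\]
which is the condition $RH_2$.
\end{proof}

\section{Intrinsic Lipschitz domains}\label{sec.intr}

We now work in $\HH^k$, where $Q=2k+2$. We replace $d$ by the equivalent
left invariant metric with gauge $(|z|^4+16t^2)^{1/4}$. Its balls are convex
in $\RR^{2k+1}$.

\subsection{The strong geometric lemma}
A {\em unit affine function} is a function $\ell(z,t)=a\cdot z+a_0$ with
$|a|=1$. It is $1$-Lipschitz, and $|\ell|$ is the distance to the vertical
plane $\{\ell=0\}$. For a domain with Ahlfors regular boundary, put
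\[
  \beta(p,r)^2=\min_\ell\;r^{-Q-1}\int_{\Gamma(p,r)}\ell^2\,d\sigma_X ,
\]
where $\ell$ runs over the unit affine functions. The boundary satisfies
the {\em strong geometric lemma} if
\begin{equation}\label{eq.sgl}
  \int_0^r\!\int_{\Gamma(p,r)}\beta(q,s)^2\,d\sigma_X(q)\frac{ds}s
  \lesssim r^{Q-1}.
\end{equation}

\begin{definition}
Let $V=\sum a_jX_j$, where $a$ is a constant unit vector. An {\em intrinsic
Lipschitz graph} is a set that meets each integral curve of $V$ exactly
once and, for some $c>0$, misses the balls $B(\exp(tV)p,c|t|)$ for all its
points $p$ and all $t\ne0$. A bounded domain is {\em intrinsic Lipschitz}
if it agrees, near each boundary point, with one side of such a graph.
\end{definition}

Such a domain is NTA. The interior and exterior balls are part of the
definition. Two nearby points are joined by a Harnack chain if we let both
flow into the domain along $\pm V$ for a time much larger than their
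distance. The perimeter is Ahlfors regular, and hence comparable to the
Hausdorff measure of dimension $Q-1$ on the boundary \cite{FSSC}. The
theorem of Chousionis, Li, and Young \cite{CLY} states that intrinsic
Lipschitz graphs in $\HH^k$ satisfy \eqref{eq.sgl} when $k\ge2$.

{\em In the next three lemmas, $\Omega\subset\HH^k$ is a bounded NTA domain
whose boundary is Ahlfors regular and satisfies \eqref{eq.sgl}.}

\subsection{A regularized distance}
We shall integrate by parts against a smooth substitute for $\delta$.
David and Mayboroda \cite{DM} and Feneuil \cite{Feneuil} used this method
for Euclidean boundaries of higher codimension. We write $X^2D$ for the
matrix $(X_iX_jD)$.

\begin{lemma}\label{lem.D}
There is a smooth function $D\approx\delta$ on $\Omega$ such that the
function $\epsilon:=\big||XD|^2-1\big|+\delta\,|X^2D|$ is bounded and
\[
  \int_{\Omega\cap B(p,r)}\epsilon^2\delta^{-1}dx\lesssim r^{Q-1},
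  \qquad p\in\pa\Omega .
\]
\end{lemma}

\begin{proof}
Take a Whitney cover of $\Omega$ by balls $U_i=B(x_i,\delta_i/4)$,
$\delta_i=\delta(x_i)$, with bounded overlap. Take a subordinate partition
of unity with $|X\phi_i|\lesssim\delta_i^{-1}$ and
$|X^2\phi_i|\lesssim\delta_i^{-2}$. Let $p_i$ be a boundary point nearest to
$x_i$, let $\beta_i=\beta(p_i,10\delta_i)$, and let $\ell_i$ realize this
minimum. Call $i$ {\em flat} if $\beta_i$ and $\delta_i$ are at most a small
constant $\varepsilon_0$.

Let $i$ be flat. Since $\ell_i$ is Lipschitz and $\sigma_X$ is Ahlfors
regular, $|\ell_i|\le\varepsilon_1\delta_i$ on $\Gamma(p_i,9\delta_i)$,
where $\varepsilon_1\to0$ as $\varepsilon_0\to0$. The two convex sets
$B(p_i,9\delta_i)\cap\{\pm\ell_i>\varepsilon_1\delta_i\}$ therefore miss
$\pa\Omega$. The exterior ball of the NTA condition meets one of them. We
choose the sign of $\ell_i$ so that the negative one lies outside $\Omega$.
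For $x\in U_i$ we then have $\ell_i\ge-\varepsilon_1\delta_i$ on
$B(x,\delta_i/2)$. Hence
\begin{equation}\label{eq.ell}
  \delta_i/4\le\ell_i\le2\delta_i\quad\text{on }U_i .
\end{equation}

Next let $i$ and $l$ be flat, with $U_i\cap U_l\ne\emptyset$. We claim that
\begin{equation}\label{eq.close}
  |\ell_i-\ell_l|+\delta_i|X\ell_i-X\ell_l|\lesssim(\beta_i+\beta_l)\delta_i
  \quad\text{on }U_i .
\end{equation}
Write $\ell_l=\lambda\ell_i+\ell'$, where $\ell'$ is affine in $z$ and has
gradient orthogonal to that of $\ell_i$. Let $\mu$ be the supremum of
$|\ell'|$ on $B(p_i,2\delta_i)$, and let $\Gamma=\Gamma(p_i,\delta_i)$.
Suppose that $\mu>0$, that $\varepsilon_1\le\tau\le1/2$, and that
$\Gamma\cap\{|\ell'|\le\tau\mu\}$ is not empty. Then
$|\nabla\ell'|\ge\mu/(6\delta_i)$, so this set lies within $C\tau\delta_i$
of the vertical subspace $\{\ell_i=\ell'=0\}$ of codimension two. By
comparing volumes, we can cover it by $C\tau^{2-Q}$ balls of radius
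$\tau\delta_i$. Its measure is thus at most $C\tau\sigma_X(\Gamma)$. Fix
$\tau$ so that this is at most $\sigma_X(\Gamma)/2$. Since
$\Gamma\subset\Gamma(p_l,10\delta_l)$ and $|\lambda|\le1$, we obtain
\[
  \mu^2\lesssim\frac1{\sigma_X(\Gamma)}\int_\Gamma(\ell_l-\lambda\ell_i)^2
  d\sigma_X\lesssim(\beta_i+\beta_l)^2\delta_i^2 .
\]
Also $1-\lambda^2=|\nabla\ell'|^2\lesssim(\beta_i+\beta_l)^2$, and
$\lambda>0$ by \eqref{eq.ell} if $\varepsilon_0$ is small. This proves
\eqref{eq.close}.

Put $D_i=\ell_i$ if $i$ is flat and $D_i=\delta_i$ otherwise, and let
$D=\sum\phi_iD_i$. Then $D\approx\delta$ and $\epsilon\lesssim1$. Writing
$D=D_i+\sum_l\phi_l(D_l-D_i)$ and using \eqref{eq.close}, we find that
$\epsilon\lesssim\sum_{U_l\cap U_i\ne\emptyset}\beta_l$ on every $U_i$ close
to the boundary. (If one of these indices is not flat, the bound is
trivial.) Finally, $\beta_i\lesssim\beta(q,s)$ for
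$(q,s)\in\Gamma(p_i,\delta_i)\times(11\delta_i,12\delta_i)$, and these sets
have bounded overlap. So \eqref{eq.sgl} bounds the sum of
$\beta_i^2\delta_i^{Q-1}$ over the balls $U_i\subset B(p,Cr)$ by
$C'r^{Q-1}$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem.carleson}
Let $u_l$ be harmonic functions in $\Omega$ with $\sum u_l^2\le1$. Then
\[
  \sum_l\int_{\Omega\cap B(p,r)}|Xu_l|^2\,\delta\,dx\lesssim r^{Q-1},
  \qquad p\in\pa\Omega .
\]
\end{lemma}

\begin{proof}
The bound $|\Delta D|\lesssim\epsilon/\delta$ is too weak, because only
$\epsilon^2/\delta$ is known to be integrable. We first show that
\begin{equation}\label{eq.div}
  \Delta D=\dv W+R,\qquad|W|\lesssim\epsilon,\quad|R|\lesssim\epsilon^2/\delta,
\end{equation}
where $\dv W=\sum X_jW_j$. Let $q=|XD|^2-1$ and $T_{ji}=[X_j,X_i]$. Since
the $T_{ji}$ are central, we have Bochner's formula
\[
  \tfrac12\Delta q=|X^2D|^2+XD\cdot X\Delta D+2\sum_{i,j}X_iD\;X_jT_{ji}D .
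\]
Put $W^1=D(\Delta D)XD$, $W^2=\frac12(DXq-qXD)$, and
$W^3_j=2D\sum_iX_iD\,T_{ji}D$. All three are $O(\epsilon)$. As $T_{ji}$ is
antisymmetric in $i$ and $j$, we have
\begin{align*}
 \dv W^1&=(1+q)\Delta D+D\,XD\cdot X\Delta D+D(\Delta D)^2,\\
 \dv W^2&=\tfrac12D\Delta q-\tfrac12q\Delta D,\\
 \dv W^3&=2D\sum_{i,j}X_iD\;X_jT_{ji}D+2D\sum_{i,j}X_jX_iD\;T_{ji}D .
\end{align*}
For $W=W^1-W^2+W^3$, Bochner's formula gives
\[
  \dv W-\Delta D=\tfrac32q\Delta D+D(\Delta D)^2-D|X^2D|^2
  +2D\sum_{i,j}X_jX_iD\;T_{ji}D .
\]
Each term on the right is $O(\epsilon^2/\delta)$, which proves
\eqref{eq.div}.

We may assume that the family $(u_l)$ is finite. Let $U=\sum u_l^2$ and
$\mathcal E=\sum|Xu_l|^2$, so that $\Delta U=2\mathcal E$ and
$|XU|\le2\mathcal E^{1/2}$. Let $\eta=\zeta\,\chi(D/s)$, $s<r$. Here $\zeta$
is a standard cut-off function for $B(p,r)$ in $B(p,2r)$, and $\chi$ is
smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Ahlfors
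regularity gives $|\{\delta<Cs\}\cap B(p,2r)|\lesssim sr^{Q-1}$. Hence
$\int(|X\eta|+D|X\eta|^2)\lesssim r^{Q-1}$, uniformly in $s$. Let
$J=\int\eta^2D\mathcal E$. Integrating by parts twice and using
\eqref{eq.div}, we get
\[
  2J=-\int\big(2\eta DX\eta+\eta^2W\big)\cdot XU
     +\int U\big(2\eta X\eta\cdot(XD-W)+\eta^2R\big).
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem.D},
$J\lesssim(Jr^{Q-1})^{1/2}+r^{Q-1}$. So $J\lesssim r^{Q-1}$, and we let
$s\to0$.
\end{proof}

\subsection{The $A_\infty$ property}
To pass from Lemma \ref{lem.carleson} to harmonic measure we adapt
Euclidean arguments of Kenig, Kirchheim, Pipher, and Toro \cite{KKPT} and of
Garnett, Mourgoglou, and Tolsa \cite{GMT}.

\begin{lemma}\label{lem.osc}
Let $E\subset\Gamma(p,r)$ be a Borel set with
$\omega(E)\ge c_1\omega(\Gamma(p,r))$, and let $u(x)=\omega^x(E)$. Then
\[
 \int_{\Omega\cap B(p,Cr)}|Xu|^2\delta\,dx\ge c\,r^{Q-1},
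\]
where $c>0$ and $C$ depend only on $c_1$ and $\Omega$.
\end{lemma}

\begin{proof}
Let $A=A_r(p)$. By (N1) and Harnack's inequality, $u\lesssim u(A)$ on
$\Omega\cap\pa B(p,2r)$. Applying (N1) to $1-\omega^x(\Gamma(p,Cr))$, with
$C$ large, gives $\omega^x(\Gamma(p,Cr))\ge1/2$ on the same set. The maximum
principle outside $B(p,2r)$ then yields
$\omega(E)\lesssim u(A)\,\omega(\Gamma(p,Cr))$. By doubling,
$u(A)\ge c_2>0$.

By Ahlfors regularity there is $q\in\pa\Omega$ with $2r\le d(p,q)\le Cr$.
By (N1), $u\le c_2/2$ at $A'=A_{\tau r}(q)$ for a fixed small $\tau$. Join
$A$ to $A'$ by a chain of boundedly many balls, whose radii are comparable
to $r$ and are a small fixed fraction of their distance to $\pa\Omega$. On
one of these balls the oscillation of $u$ is bounded below. By the interior
estimate for harmonic functions and the Poincar\'e inequality
\cite{Jerison86}, $\int|Xu|^2\gtrsim r^{Q-2}$ on a concentric ball on which
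$\delta\approx r$.
\end{proof}

\begin{theorem}\label{thm.Ainf}
Let $\Omega\subset\HH^k$, $k\ge1$, be a bounded NTA domain whose boundary is
Ahlfors regular and satisfies \eqref{eq.sgl}. Then $\omega\in A_\infty$.
\end{theorem}

\begin{proof}
Fix a system of dyadic cubes on $\pa\Omega$ \cite{HK}. This is a nested
sequence of Borel partitions, in which each cube lies between two surface
balls with radii comparable to the scale of its generation. By (N2) there
is $C_0\ge1$ such that the parent of any small cube $I$ has harmonic
measure at most $C_0\omega(I)$. Put $K=2C_0$. We shall prove that, for every
small cube $I_0$, every Borel set $E\subset I_0$, and every integer
$N\ge1$,
\begin{equation}\label{eq.Ainf}
  \omega(E)<K^{-N}\omega(I_0)\quad\Longrightarrow\quad
  \sigma_X(E)\le CN^{-1}\sigma_X(I_0).
\end{equation}
Both measures are doubling, so this implies $\omega\in A_\infty$ by the
theorem of Coifman and Fefferman \cite{CF}, whose proof applies to any
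system of dyadic cubes.

By outer regularity we may assume that $E$ is relatively open in $I_0$. For
$1\le j\le N$, let $\mathcal F_j$ be the family of maximal cubes
$I\subset I_0$ with $\omega(E\cap I)>K^{-j}\omega(I)$. Let $O_j$ be their
union, and let $O_0=\emptyset$. Then $E\subset O_1\subset\dots\subset O_N$.
For $I\in\mathcal F_j$, maximality gives
$\omega(E\cap I)\le C_0K^{-j}\omega(I)$. Hence
\[
  \omega(I\cap O_{j-1})\le K^{j-1}\omega(E\cap I)\le\omega(I)/2 .
\]
The sets $E_{j,I}=I\smallsetminus O_{j-1}$ are therefore pairwise disjoint
and satisfy the hypothesis of Lemma \ref{lem.osc} at the scale of $I$. The
functions $u_{j,I}(x)=\omega^x(E_{j,I})$ satisfy $\sum u_{j,I}^2\le1$. Let
$\Gamma(p,r)\supset I_0$ be a surface ball of comparable size. Lemmas
\ref{lem.osc} and \ref{lem.carleson} give
\[
  N\sigma_X(E)\le\sum_{j=1}^N\sum_{I\in\mathcal F_j}\sigma_X(I)
  \lesssim\sum_{j,I}\int_{\Omega\cap B(p,Cr)}|Xu_{j,I}|^2\delta\,dx
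  \lesssim\sigma_X(I_0).
\]
This proves \eqref{eq.Ainf}.
\end{proof}

Combining this theorem with \cite{CLY}, we obtain our last result.

\begin{corollary}\label{cor.intr}
Let $\Omega$ be a bounded intrinsic Lipschitz domain in $\HH^k$, $k\ge2$.
Then $\omega\in A_\infty$. In particular, harmonic measure and horizontal
perimeter are mutually absolutely continuous, and the Dirichlet problem is
solvable in $L^p$ for all sufficiently large $p$.
\end{corollary}

\begin{remark}
Some intrinsic Lipschitz graphs in $\HH^1$ do not satisfy \eqref{eq.sgl}
\cite{CLY2}, so the proof of Corollary \ref{cor.intr} does not extend to
$k=1$. Theorems \ref{thm.main}, \ref{thm.step2}, and \ref{thm.Ainf} do
apply in $\HH^1$.
\end{remark}

\end{document}
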